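\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Log CY boundaries from rational self-maps]{Log Calabi--Yau boundaries from rational self-maps and infinite sums of divisors}
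\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a normal projective complex variety is of Calabi--Yau type if it has a rational self-map with dominant topological degree and effective ramification. The proof rests on a truncation theorem for log canonical infinite sums of divisors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a normal projective complex variety of dimension $n\geq1$, and let $B$ be an effective $\Q$-Weil divisor on $X$.
We say that $(X,B)$ is of \emph{Calabi--Yau type} if some $\Q$-divisor $\Theta\geq B$ satisfies $K_X+\Theta\sim_\Q0$ and makes $(X,\Theta)$ log canonical (lc).
For $B=0$ we apply the term to $X$.
Recall that a surjective endomorphism $h$ of $X$ is \emph{int-amplified} if $h^*L-L$ is ample for some ample $L$, and \emph{polarized} if one can arrange $h^*L\sim qL$ with $q>1$.

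The subject begins with a conjecture of Broustet and Gongyo.

\begin{conjecture}[{\cite[Conjecture 1.2]{BG}}]\label{conj:BG}
If $X$ has a polarized endomorphism, then $X$ is of Calabi--Yau type.
\end{conjecture}

They treated surfaces and Mori dream spaces.
Smooth rationally connected varieties, smooth threefolds and Gorenstein terminal threefolds followed in \cite{Yos21}, \cite{Meng} and \cite{CZ}.
Yoshikawa \cite[Theorem 1.2]{Yos26} then proved that $(X,B)$ is of Calabi--Yau type when $h$ is int-amplified, $K_X+B$ is $\Q$-Cartier, and
\[
 R_{h,B}:=R_h+B-h^*B\geq0,
\]
where $R_h$ is the ramification divisor.
This settles the conjecture for varieties that are $\Q$-Gorenstein or of klt type.
His proof starts from the series
\begin{equation}\label{eq:series}
 B+\sum_{j\geq1}(\deg h)^{-j}\,h^j_*R_{h,B},
\end{equation}
which is lc and has class $-K_X$.
To replace it by a finite sum, he constructs divisorial eigenvaluations and extracts them equivariantly, a method related to that of Luo and Meng \cite{LM}.
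These steps require $h$ to be a morphism.

We consider dominant rational maps $h\colon X\dashrightarrow X$.
Such a map has \emph{dominant topological degree} if $\deg h$ exceeds its $(n-1)$st dynamical degree; see Section~\ref{sec:notation}.
Int-amplified endomorphisms have this property.
We say that $h$ is \emph{finite in codimension one} if it is a small birational map $X\dashrightarrow X'$ to a normal projective variety followed by a finite morphism $X'\to X$.
In that case $R_{h,B}$ is defined as a $\Q$-Weil divisor on $X$.

Our main theorem is as follows.

\begin{theorem}\label{thm:main}
Let $X$ be a normal projective complex variety, let $B$ be an effective $\Q$-Weil divisor, and let $h\colon X\dashrightarrow X$ be a rational map with dominant topological degree.
Assume one of the following.
\begin{enumerate}
\item[(a)] The map $h$ is finite in codimension one, and $R_{h,B}\geq0$.
\item[(b)] The divisor $K_X+B$ is $\Q$-Cartier, and log discrepancies satisfy $A_{X,B}(h_*v)\geq A_{X,B}(v)$ for every divisorial valuation $v$.
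\end{enumerate}
Then $(X,B)$ is of Calabi--Yau type.
\end{theorem}

If $h$ is a morphism and $K_X+B$ is $\Q$-Cartier, then $A_{X,B}(h_*v)-A_{X,B}(v)=v(R_{h,B})$.
Hence each case contains \cite[Theorem 1.2]{Yos26}.
In case (b), the map may contract and extract divisors.
In case (a), nothing is assumed about the singularities, and we obtain the following special case.

\begin{corollary}\label{cor:BG}
Every normal projective complex variety with an int-amplified endomorphism is of Calabi--Yau type.
In particular, Conjecture~\ref{conj:BG} holds.
\end{corollary}

Some hypothesis on ramification is necessary in Theorem~\ref{thm:main}, since every rational variety has rational self-maps with dominant topological degree.
The strict inequality between degrees is also necessary, as the product of $\mathbf P^1$ with a curve of genus two shows.

Theorem~\ref{thm:main} follows from a result that involves no dynamics.
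A \emph{summable divisor} on a smooth projective variety $Y$ is a possibly infinite real combination $T=\sum t_DD$ of prime divisors with $\sum|t_D|\deg D<\infty$.
It has a numerical class and log discrepancies, and we call it \emph{sub-lc} if the latter are nonnegative.

\begin{theorem}\label{thm:truncation}
Let $\pi\colon Y\to X$ be a resolution of a normal projective complex variety, and let $B$ be an effective $\Q$-divisor on $X$.
Let $T$ be a sub-lc summable divisor on $Y$ with
\[
 K_Y+T\equiv0,\qquad \pi_*T\geq B.
\]
Then there is a $\Q$-divisor $\Theta\geq B$, supported on finitely many components of $\pi_*T$, such that $(X,\Theta)$ is lc and $K_X+\Theta\sim_\Q0$.
Its crepant pullback to $Y$ can be taken arbitrarily close to $T$.
\end{theorem}

This applies equally to towers of covers that do not come from a self-map.

\begin{corollary}\label{cor:tower}
Let $(X_i,B_i)$, $i\geq0$, be projective lc pairs, and let $f_i\colon X_{i+1}\to X_i$ be finite surjective morphisms with $R_{f_i}+B_{i+1}-f_i^*B_i\geq0$.
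Write $p_i\colon X_i\to X_0$ for the composite.
If $(\deg p_i)^{-1}p_{i*}(K_{X_i}+B_i)$ tends to zero in $N^1(X_0)_\R$, then $(X_0,B_0)$ is of Calabi--Yau type.
\end{corollary}

We now sketch the proofs.
A rational map with dominant topological degree determines a sub-lc summable divisor $T_h$ of class $-K_Y$, which generalizes \eqref{eq:series}; see Proposition~\ref{prop:limit}.
Conditions (a) and (b) are used only to show that $\pi_*T_h\geq B$.

The main step is Theorem~\ref{thm:stability}.
It says that a $\Q$-divisor close to $T$ and effective on $X$ is lc once it satisfies finitely many linear conditions determined by $T$.
Outside the non-klt locus of $T$, closeness is enough.
For a component $C$ of that locus, Xu's theorem \cite{Xu} gives a quasi-monomial valuation $v$ with center $C$ and log discrepancy zero.
We impose that the log discrepancy vanish to first order at $v$.
We then take initial terms along $v$, which gives a problem of the same kind on a model of the residue field of $v$.
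Induction on dimension and inversion of adjunction yield log canonicity near $C$.
The valuation $v$ need not be divisorial or invariant.

Several ideas come from \cite{Yos26}: averaging log discrepancies over preimages, confining the non-lc locus, applying Xu's theorem, and correcting a truncation by linear conditions.
The approximation of $v$ by divisors of small log discrepancy follows Li and Xu \cite{LX}.
The minimal model argument in Proposition~\ref{prop:adjunction} is modeled on Hacon's proof of inversion of adjunction \cite{Hacon}.

\section{Notation and terminology}\label{sec:notation}

\begin{itemize}
\item
We work over $\C$ and use the terminology of \cite{KM}.
Resolutions are projective.
A $\Q$-divisor is a finite sum and may have negative coefficients.
For a birational morphism $\mu\colon Y'\to Y$, the \emph{crepant pullback} $\Delta'$ of $\Delta$ is defined by $K_{Y'}+\Delta'=\mu^*(K_Y+\Delta)$.

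\item
Valuations are real valuations of the function field, trivial on $\C$, with the topology of pointwise convergence.
We write $\kappa(v)$ for the residue field of $v$, and $h_*v:=v\circ h^*$.
Centers are irreducible closed subsets.

For $Y$ smooth and projective, $A_Y$ is the log discrepancy function of \cite[Section 5]{JM}.
It is homogeneous, lower semicontinuous, and positive on nontrivial valuations.
We only consider valuations with $A_Y(v)<\infty$.
If a finite divisor $\Delta$ is sub-lc on an open set, then $v(\Delta)\leq A_Y(v)$ for every $v$ whose center meets that set.

\item
Degrees on $Y$ are taken with respect to a fixed very ample divisor $H$.
The class in $N^1(Y)_\R$ of an effective divisor $D$ has norm $O(\deg D)$.
Multiplicities are bounded by the degree, so \cite[Proposition 5.10]{JM} gives
\begin{equation}\label{eq:degree}
 0\leq v(D)\leq(\deg D)\,A_Y(v).
\end{equation}

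\item
Let $h\colon Y\dashrightarrow Y$ be dominant of degree $d$, where $\dim Y=n$.
Choose a smooth projective $Y_N$ and morphisms $\mu_N,g_N\colon Y_N\to Y$ with $\mu_N$ birational and $g_N=h^N\circ\mu_N$.
The map $h$ has \emph{dominant topological degree} if, for some $\theta<1$,
\begin{equation}\label{eq:dominant}
 \mu_N^*H\cdot(g_N^*H)^{n-1}=O(\theta^Nd^N).
\end{equation}
Replacing $H$ by a nef and big divisor changes the left side by a bounded factor, so the condition is birational.
For an int-amplified endomorphism, choose an ample $L$ and $\lambda>1$ with $h^*L-\lambda L$ ample.
Then $L\cdot((h^N)^*L)^{n-1}\leq\lambda^{-N}d^NL^n$, which gives \eqref{eq:dominant}.
\end{itemize}

Besides the minimal model program of \cite{BCHM}, we use the following results.

\begin{enumerate}
\item[(R1)] (Hashizume \cite{Has}.)
Let $X$ be normal and projective.
Suppose that for every prime divisor $E$ over $X$ and every $\epsilon>0$ there is $\Delta\geq0$ with $K_X+\Delta$ $\Q$-Cartier and $A_{X,\Delta}(E)>-\epsilon$, so that $X$ is \emph{pseudo-lc}.
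Then there is a small projective birational morphism $X'\to X$ with $X'$ $\Q$-Gorenstein and lc.

\item[(R2)] (Xu \cite[Theorem 1.1]{Xu}.)
Let $(R,\mathfrak m)$ be the local ring of a klt variety $X$ at a scheme point, and let $\mathfrak a_\bullet$ be a graded sequence of $\mathfrak m$-primary ideals.
If the infimum of $A_X(v)/v(\mathfrak a_\bullet)$ over valuations centered at $\mathfrak m$ is finite, then a quasi-monomial valuation attains it.
The reduction to closed points by a field extension is written out in the proof of \cite[Proposition 5.10]{Yos26}.

\item[(R3)] (Dlt blow-ups, due to Hacon; see \cite[Theorem 2.10]{FH}.)
Let $X$ be normal and projective, with $\Delta\geq0$ and $K_X+\Delta$ $\Q$-Cartier.
There is a projective birational morphism $W\to X$, with $W$ $\Q$-factorial, such that the crepant pullback of $\Delta$ is $\Gamma+N$, where $(W,\Gamma)$ is dlt, $N\geq0$, and $\Supp N\subseteq\lfloor\Gamma\rfloor$.
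The image of $\Supp N$ is the non-lc locus of $(X,\Delta)$.

\item[(R4)] (Ambro, Fujino; see \cite[Theorem 11.1]{Fuj}.)
Let $(W,\Gamma)$ be lc, let $\varphi\colon W\to W'$ be a projective contraction with $-(K_W+\Gamma)$ $\varphi$-ample, and let $\Sigma$ be a union of lc centers.
Then $R^1\varphi_*\mathcal I_\Sigma=0$.
Thus $\cO_{W'}\to\varphi_*\cO_\Sigma$ is surjective, and $\Sigma$ meets every fiber in a connected set.

\item[(R5)] (Izumi's theorem; see \cite{Rees}.)
If $w,w'$ are divisorial valuations centered at the same closed point $x$ of a normal variety $X$, then $w'\leq Mw$ on $\cO_{X,x}$ for some $M$.

\item[(R6)] (Gongyo \cite[Theorem 1.2]{Gon}.)
A projective lc pair $(W,\Delta)$ with $K_W+\Delta\equiv0$ satisfies $K_W+\Delta\sim_\Q0$.
\end{enumerate}

\section{Summable divisors and corrections}

We set up the approximation of infinite sums by $\Q$-divisors, and locate the set where an approximation can fail to be lc.
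Throughout, $\pi\colon Y\to X$ is a resolution of a normal projective variety.

\subsection{Summable divisors}
The summable divisors $T=\sum t_DD$ on $Y$ form a Banach space with norm $\|T\|:=\sum|t_D|\deg D$, in which $\Q$-divisors are dense.
The numerical class extends continuously to this space.
So do pullback and pushforward under birational morphisms of smooth projective varieties.
Put
\[
 v(T):=\sum t_D\,v(D),\qquad A_T(v):=A_Y(v)-v(T).
\]
By \eqref{eq:degree},
\begin{equation}\label{eq:continuity}
 |A_T(v)-A_{T'}(v)|\leq\|T-T'\|\,A_Y(v).
\end{equation}

\begin{definition}
A summable divisor $T$ on $Y$ is
\begin{enumerate}
\item \emph{sub-lc} if $A_T(v)\geq0$ for every divisorial valuation $v$;
\item \emph{admissible over $X$} if $K_Y+T$ is numerically trivial over $X$ and $\pi_*T\geq0$.
\end{enumerate}
\end{definition}

Both properties pass to limits.
If $T$ is sub-lc and $\Delta$ is a $\Q$-divisor with $\|\Delta-T\|<\epsilon$, then $\Delta/(1+\epsilon)$ is sub-lc.
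Letting $\epsilon\to0$ shows that $A_T(v)\geq0$ for all valuations $v$.

Let $Y'\to Y$ be a higher resolution.
Crepant pullback and pushforward are mutually inverse bijections between the admissible divisors on $Y$ and on $Y'$.
Indeed, an admissible divisor on $Y'$ differs from the crepant pullback of its pushforward by a finite exceptional divisor that is numerically trivial over $Y$, hence zero.
These bijections are continuous and preserve $\Q$-divisors and log discrepancies.
We therefore replace $Y$ by higher resolutions freely.

\subsection{Linear conditions and corrections}

\begin{definition}
A \emph{linear condition at $T$} is a continuous affine function $\lambda$ on the space of summable divisors which takes rational values on $\Q$-divisors and vanishes at $T$.
A divisor $\Delta$ \emph{satisfies} the condition if $\lambda(\Delta)=0$.
\end{definition}

\begin{lemma}\label{lem:correction}
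Let $T$ be admissible over $X$, and let $B$ be a $\Q$-divisor with $0\leq B\leq\pi_*T$.
Fix finitely many linear conditions at $T$.
Then $T$ is a limit of admissible $\Q$-divisors $\Delta_k$ which satisfy these conditions, are supported on components of $T$, and have $\pi_*\Delta_k\geq B$.
\end{lemma}

\begin{proof}
Add to the conditions the intersection numbers of $K_Y+\Delta$ with finitely many curves spanning $N_1(Y/X)$.
Let $\lambda$ be the resulting affine map to $\R^s$, and let $\ell$ be its linear part.
Let $B'$ be the strict transform of $B$, and put $G:=T-B'$.
Choose $\Q$-divisors $G_k\to G$ such that each nonzero coefficient of $G_k$ has the sign of the corresponding coefficient of $G$.
Choose components $D_1,\ldots,D_m$ of $G$ such that the rational vectors $\ell(D_i)$ form a basis of the span of all $\ell(D)$, with $D$ a component of $G$.

The vector $\lambda(B'+G_k)=\ell(G_k-G)$ is rational, lies in this span, and tends to zero.
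It therefore equals $\sum_i\epsilon_{k,i}\ell(D_i)$ with rational $\epsilon_{k,i}\to0$.
Put
\[
 \Delta_k:=B'+G_k-\sum_i\epsilon_{k,i}D_i.
\]
Then $\lambda(\Delta_k)=0$.
For large $k$, the last sum does not change the sign of any coefficient of $G_k$.
Hence $\pi_*\Delta_k\geq B$.
\end{proof}

\subsection{The non-klt locus}
For a sub-lc $T$, let $Z(T)\subseteq X$ be the union of the centers of the nontrivial valuations with $A_T(v)=0$.
The compactness argument below is the one used in \cite[Lemma 5.4]{Yos26}.

\begin{lemma}\label{lem:locus}
The set $Z(T)$ is closed, and each of its irreducible components is the center of a nontrivial valuation with $A_T(v)=0$.
There is $c>0$ such that $A_T(v)\geq cA_Y(v)$ whenever the center of $v$ is not contained in $Z(T)$.
\end{lemma}

\begin{proof}
Let $x\notin Z(T)$ be a scheme point.
Let $\mathcal V$ be the set of valuations, including the trivial one, which are nonnegative on $\cO_{X,x}$ and have $A_Y(v)\leq1$.
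By \eqref{eq:degree} and lower semicontinuity, $\mathcal V$ is a closed subset of a product of bounded intervals.
It is therefore compact.
By \eqref{eq:continuity}, the function $v\mapsto v(T)$ is a uniform limit of continuous functions on $\mathcal V$.
It satisfies $v(T)\leq A_Y(v)\leq1$, and the value $1$ is excluded because $x\notin Z(T)$.
By homogeneity, there is $0<c<1/3$ with $v(T)\leq(1-3c)A_Y(v)$ for all $v$ that are nonnegative on $\cO_{X,x}$.

Choose a $\Q$-divisor $\Delta$ with $\|\Delta-T\|<c$.
Then $\Delta/(1-2c)$ is sub-lc over $x$, hence over an open neighborhood $U$ of $x$.
This gives $A_T(v)\geq cA_Y(v)$ whenever the center of $v$ meets $U$.
In particular, $U\cap Z(T)=\varnothing$.
So $Z(T)$ is closed, and finitely many such $U$ cover its complement, which gives a uniform $c$.
Finally, the generic point of a component of $Z(T)$ lies in one of the defining centers, and that center must be the component.
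\end{proof}

\section{The limit divisor of a rational map}

We construct the summable divisor to which Theorem~\ref{thm:truncation} will be applied.
Let $h\colon Y\dashrightarrow Y$ be dominant of degree $d$.
For a homogeneous function $\phi$ on divisorial valuations, define another such function by
\[
 (P_h\phi)(\ord_D):=\frac1d\sum_E[\C(E):\C(D)]\,\phi(\ord_E).
\]
Here $D$ is a prime divisor over $Y$, and $E$ runs over the prime divisors over $Y$ with $h_*\ord_E=e_E\ord_D$ for some $e_E>0$.
Since $\sum_Ee_E[\C(E):\C(D)]=d$, the value $(P_h\phi)(v)$ is a weighted mean of the values $\phi(u)$ with $h_*u=v$.
One has $P_{h^N}=P_h^N$.
For a rational function $a\neq0$, the operator $P_h$ sends $u\mapsto u(a)$ to $v\mapsto v(\Nm_ha)/d$, where $\Nm_h$ is the field norm.

\begin{proposition}\label{prop:limit}
Suppose that $h$ has dominant topological degree.
There is a sub-lc summable divisor $T_h$ on $Y$ with $K_Y+T_h\equiv0$ such that
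\begin{equation}\label{eq:coefficient}
 \coeff_DT_h=1-\lim_{N\to\infty}(P_h^NA_\Gamma)(\ord_D)
\end{equation}
for every prime divisor $D\subseteq Y$ and every $\Q$-divisor $\Gamma$ on $Y$.
\end{proposition}

\begin{proof}
Let $\Gamma_N$ be the crepant pullback of $\Gamma$ by $\mu_N$, and put
\[
 \Phi_N(\Gamma):=d^{-N}g_{N*}(\Gamma_N+R_{g_N}).
\]
The morphism $g_N$ is finite over the generic point of $D$.
The coefficient of $\Gamma_N+R_{g_N}$ along a divisor $E$ above $D$ is $e_E-A_\Gamma(\ord_E)$, where $e_E$ is the ramification index.
Hence
\begin{equation}\label{eq:PhiN}
 \coeff_D\Phi_N(\Gamma)=1-(P_h^NA_\Gamma)(\ord_D).
\end{equation}
For a prime divisor $G\subseteq Y$, choose $k$ with $|kH-G|\neq\varnothing$.
Then $\deg g_{N*}\mu_N^*G\leq k\,\mu_N^*H\cdot(g_N^*H)^{n-1}$.
So \eqref{eq:dominant} gives, for fixed $\Gamma$ and $\Gamma'$,
\begin{equation}\label{eq:contraction}
 \|\Phi_N(\Gamma)-\Phi_N(\Gamma')\|=d^{-N}\|g_{N*}\mu_N^*(\Gamma-\Gamma')\|=O(\theta^N).
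\end{equation}

Suppose now that $K_Y+\Gamma\sim_\Q0$, say $m\Gamma=-\dv\omega$ for a rational $m$-canonical form $\omega$.
Write $\omega=a\cdot(h^N)^*\omega$.
The ramification formula \cite[Proposition 5.20]{KM} gives $A_\Gamma(u)=A_\Gamma(h^N_*u)+u(a)/m$.
Averaging, we get
\[
 (P_h^NA_\Gamma)(v)=A_\Gamma(v)+\frac{v(\Nm_{h^N}a)}{md^N}.
\]
This is the log discrepancy function of $\Gamma-\dv(\Nm_{h^N}a)/(md^N)$, and by \eqref{eq:PhiN} that divisor is $\Phi_N(\Gamma)$.
Consequently
\[
 K_Y+\Phi_N(\Gamma)\sim_\Q0,\qquad
 A_{\Phi_N(\Gamma)}=P_h^NA_\Gamma,\qquad
 \Phi_{N+1}(\Gamma)=\Phi_N(\Phi_1(\Gamma)).
\]

Take $\Gamma^0:=-\dv(d\log x_1\wedge\dots\wedge d\log x_n)$ for a transcendence basis $x_1,\ldots,x_n$ of the function field.
This form has at most simple poles on every smooth model, so $\Gamma^0$ is sub-lc.
Hence every $\Phi_N(\Gamma^0)$ is sub-lc.
By \eqref{eq:contraction} with $\Gamma'=\Phi_1(\Gamma^0)$, these divisors form a Cauchy sequence.
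Let $T_h$ be the limit.
By \eqref{eq:contraction} again, $\Phi_N(\Gamma)\to T_h$ for every $\Gamma$, and \eqref{eq:coefficient} follows.
\end{proof}

\section{Birational models and quasi-monomial valuations}

We first reduce to a $\Q$-factorial klt variety, where Xu's theorem applies.
We then prove a lemma for building models with prescribed exceptional divisors.

\begin{lemma}\label{lem:klt}
Suppose that some sub-lc summable divisor $T$ is admissible over $X$.
Then there is a projective birational morphism $W\to X$, with $W$ $\Q$-factorial and klt, such that every divisor admissible over $X$ is admissible over $W$.
\end{lemma}

\begin{proof}
We check the hypothesis of (R1).
Let $E$ be a prime divisor over $X$, which we may assume lies on $Y$.
Choose $G\geq0$ on $Y$ with $-G$ ample over $X$.
Given a rational $\epsilon>0$, Lemma~\ref{lem:correction} provides an admissible $\Q$-divisor $\Delta$ with $A_\Delta(E)>-\epsilon$.
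The divisor $-(K_Y+\Delta+\epsilon G)$ is ample over $X$.
So there is $L\geq0$, not containing $E$, with $K_Y+\Delta+\epsilon G+L\sim_{\Q,X}0$.
Then $\Delta':=\pi_*(\Delta+\epsilon G+L)$ is effective, $K_X+\Delta'$ is $\Q$-Cartier, and
\[
 A_{X,\Delta'}(E)>-\epsilon(1+\coeff_EG).
\]

Let $X'\to X$ be given by (R1), and let $W\to X'$ be a dlt blow-up of $(X',0)$.
The pullback of $K_{X'}$ is $K_W+\Gamma$ with $\Gamma\geq0$, and $W$ is $\Q$-factorial and klt.
We may assume that $Y$ dominates $W$.
Let $\Delta$ be a $\Q$-divisor admissible over $X$, with pushforward $\Delta_W$.
By the negativity lemma \cite[Lemma 3.39]{KM}, $K_Y+\Delta$ is the pullback of $K_W+\Delta_W$.
Thus $\Delta_W-\Gamma$ is numerically trivial over $X'$.
Its pushforward to $X'$ is effective, because $X'\to X$ is small.
The negativity lemma now gives $\Delta_W\geq\Gamma\geq0$.
The case of summable divisors follows by Lemma~\ref{lem:correction}.
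\end{proof}

Suppose that $X$ is $\Q$-factorial.
For a prime divisor $D\subseteq X$, the exceptional coefficients of $\pi^*D$ depend linearly on the numerical class of the strict transform of $D$.
They are therefore bounded by a constant times its degree.
If $T$ is admissible and $\pi_*T=\sum t_DD$, it follows that $\sum t_D\pi^*D$ is summable.
By the negativity lemma, $T$ is the crepant pullback of $\pi_*T$.
Thus
\begin{equation}\label{eq:onX}
 A_T(v)=A_X(v)-\sum_{D\subseteq X}t_D\,v(D),\qquad t_D\geq0.
\end{equation}

\begin{lemma}\label{lem:qm}
Let $X$ be $\Q$-factorial and klt, and let $T$ be sub-lc and admissible over $X$.
Every irreducible component $C$ of $Z(T)$ is the center of a quasi-monomial valuation $v$ with $A_T(v)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:locus}, there is $v_0$ with center $C$ and $A_T(v_0)=0$.
Let $R$ be the local ring at the generic point of $C$, and put $\mathfrak a_m:=\{g\in R\mid v_0(g)\geq m\}$.
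By (R2), there is a quasi-monomial $v$ with center $C$ such that $v(\mathfrak a_\bullet)=1$ and $A_X(v)\leq A_X(v_0)$.
The first property gives $v\geq v_0$ on $R$.
By \eqref{eq:onX}, $0\leq A_T(v)\leq A_T(v_0)=0$.
\end{proof}

\begin{lemma}\label{lem:completion}
Let $(X',\Gamma)$ be a projective klt pair, and let $Y'\to X'$ be a projective birational morphism from a normal variety.
Let $U\subseteq Y'$ be a dense open set such that $A_{X',\Gamma}(E)\leq1$ for every prime divisor $E$ of $U$.
Then there is a projective birational morphism $W\to X'$, with $W$ normal, such that $U$ is an open subset of $W$ and every exceptional divisor of $W\to X'$ meets $U$.
\end{lemma}

\begin{proof}
Take a log resolution $Y''$ of $(X',\Gamma)$ with a morphism $\mu\colon Y''\to Y'$, and let $\Gamma''$ be the crepant pullback.
Choose an effective $\Q$-divisor $F$ whose components are exactly the $X'$-exceptional prime divisors that are not divisors of $U$, such that $\Gamma''+F$ has coefficients in $[0,1)$.
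Let $L$ be ample on $Y'$, and let $\epsilon>0$ be rational.
Since
\[
 F+\epsilon\mu^*L\sim_{\Q,X'}K_{Y''}+\Gamma''+F+\epsilon\mu^*L,
\]
this divisor has an ample model $W$ over $X'$ by \cite[Theorem 1.2]{BCHM}.

Fix $G\geq0$ with $G\sim_{\Q,X'}-\mu^*L$.
If $D\geq0$ and $D\sim_{\Q,X'}F+\epsilon\mu^*L$, then $D+\epsilon G\geq F$, because $F$ is exceptional.
For small $\epsilon$, every component of $F$ therefore lies in the relative stable base locus and is contracted on $W$.

Over $U$, the divisor $F$ is $\mu$-exceptional.
For $m$ sufficiently divisible, the sections of $m(F+\epsilon\mu^*L)$ over an affine open subset of $X'$ thus restrict on $U$ to sections of $m\epsilon L$.
They include all sections coming from $Y'$.
So $U\to W$ is a dominant immersion, hence an open immersion.
\end{proof}

\section{Adjunction and the proof of the main theorem}

We restrict divisors to the residue field of a quasi-monomial valuation and then argue by induction on dimension.
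In Sections~\ref{sec:initial} and~\ref{sec:inversion}, $X$ is $\Q$-factorial and klt, $T$ is sub-lc and admissible over $X$, and $v$ is a nontrivial quasi-monomial valuation with center $C$ and $A_T(v)=0$.

\subsection{Initial divisors}\label{sec:initial}
By \cite[Lemma 3.6]{JM}, after enlarging $Y$ there is a simple normal crossings divisor, containing the exceptional divisors of $\pi$, with the following property.
The valuation $v$ is monomial along a component $S$ of an intersection $F_1\cap\dots\cap F_r$ of its components, and the weights $\alpha\in\R_{>0}^r$ are linearly independent over $\Q$.
In particular, $\kappa(v)=\C(S)$.
Let $z_i$ be local equations of the $F_i$.
Write $v_\beta$ for the monomial valuation with weights $\beta\in\R_{>0}^r$, and put $\one:=(1,\ldots,1)$.

For a prime divisor $D\subseteq Y$, there is a unique $\nu(D)\in\Z_{\geq0}^r$ with $v(D)=\langle\alpha,\nu(D)\rangle$.
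Near any point of $S$, an equation of $D$ is a finite sum
\begin{equation}\label{eq:expansion}
 uz^{\nu(D)}+\sum_{\langle\alpha,\nu'\rangle>v(D)}u_{\nu'}z^{\nu'}
\end{equation}
with regular coefficients and $u|_S\neq0$.
The functions $u|_S$ define an effective divisor $\ini(D)$ on $S$, and
\[
 \ini(D)\sim\Bigl(D-\sum_i\nu_i(D)F_i\Bigr)\Big|_S.
\]
By \eqref{eq:degree}, $\nu(D)=O(\deg D)$, and hence $\deg\ini(D)=O(\deg D)$.
So $\nu$ and $\ini$ extend to continuous linear maps on summable divisors.
For a $\Q$-divisor $\Delta$ with $\nu(\Delta)=\one$, adjunction gives
\begin{equation}\label{eq:adjclass}
 K_S+\ini(\Delta)\sim_\Q(K_Y+\Delta)|_S.
\end{equation}

\begin{lemma}\label{lem:derivative}
One has $\nu(T)=\one$, and $\ini(T)$ is sub-lc on $S$.
Moreover, there is $M$ such that
\begin{equation}\label{eq:lipschitz}
 A_T(v_\beta)\leq M|\beta-s\alpha|\qquad(\beta\in\R_{>0}^r,\ s>0).
\end{equation}
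\end{lemma}

\begin{proof}
Write $T=\sum t_DD$ on $Y$, so that $A_T(v_\beta)=\langle\beta,\one\rangle-\sum t_Dv_\beta(D)$.
If $|\beta_i-\alpha_i|\leq\epsilon\alpha_i$ for all $i$, then $|v_\beta(D)-v(D)|\leq\epsilon v(D)$.
Since $\sum|t_D|v(D)<\infty$ and $A_T(v)=0$, homogeneity gives \eqref{eq:lipschitz}.
For each $D$, one has $v_\beta(D)=\langle\beta,\nu(D)\rangle$ for $\beta$ near $\alpha$.
By dominated convergence, the function $\beta\mapsto A_T(v_\beta)$ has gradient $\one-\nu(T)$ at $\alpha$.
It has a minimum there, so $\nu(T)=\one$.

Let $G$ be a prime divisor over $S$, and let $\xi$ be the generic point of its center.
Identify $\widehat\cO_{Y,\xi}$ with $\widehat\cO_{S,\xi}[[z_1,\ldots,z_r]]$.
For $s>0$, set
\[
 w_s\Bigl(\sum u_\nu z^\nu\Bigr):=\min_\nu\bigl(\langle\alpha,\nu\rangle+s\ord_G(u_\nu)\bigr).
\]
This valuation is monomial in $z_1,\ldots,z_r$ and an equation of $G$.
Its restriction to $\C(Y)$ therefore satisfies $A_Y(w_s)\leq\langle\alpha,\one\rangle+sA_S(G)$, by \cite[Proposition 5.13]{JM}.
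For each $D$,
\[
 0\leq\frac{w_s(D)-v(D)}s\leq\ord_G(\ini(D)),
\]
with equality on the right for small $s$.
Since $v(T)=\langle\alpha,\one\rangle$, we obtain
\[
 0\leq\frac{A_T(w_s)}s\leq A_S(G)-\sum_Dt_D\frac{w_s(D)-v(D)}s.
\]
By dominated convergence, the right side tends to $A_{\ini(T)}(G)$ as $s\to0$.
\end{proof}

We shall also need a description of $\ini(\Delta)$ that does not refer to $Y$.
Choose functions $y_1,\ldots,y_{n-r}$ of value zero whose residues form a transcendence basis of $\kappa(v)$.
Let $\omega=g\,(d\log z\wedge dy)^{\otimes m}$ be a rational $m$-canonical form with $v(g)=0$, and put
\[
 \Res_v\omega:=\bar g\,(d\bar y)^{\otimes m}.
\]
Up to a nonzero constant, this is unchanged if we change $y$ or replace $z$ by any $r$ functions with $\Q$-linearly independent values.
This follows by computing the Jacobian: the derivations $z_i\partial/\partial z_i$ send the valuation ring into its maximal ideal, and the $\partial/\partial y_j$ preserve both.

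Let $\Delta$ be an admissible $\Q$-divisor with $\nu(\Delta)=\one$.
If $\omega$ generates $\cO_X(m(K_X+\pi_*\Delta))$ on an open set meeting $C$, then \eqref{eq:expansion} gives, over that set,
\begin{equation}\label{eq:residue}
 m\ini(\Delta)=-\dv_S(\Res_v\omega).
\end{equation}

\subsection{Adjunction and its inversion}\label{sec:inversion}
The divisor $\ini(\Delta)$ need not be effective on $S$.
For the induction we need one model of $\kappa(v)$ on which it is effective for all the divisors $\Delta$ under consideration.

\begin{proposition}\label{prop:adjunction}
There are $\delta>0$, a normal projective variety $V$ with function field $\kappa(v)$, and a resolution $S'\to V$ dominating $S$, with the following property.
Write $\rho(\Delta)$ for the crepant pullback of $\ini(\Delta)$ to $S'$.
Let $\Delta$ be a $\Q$-divisor admissible over $X$ with $\nu(\Delta)=\one$ and $\|\Delta-T\|<\delta$.
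Then:
\begin{enumerate}
\item $\rho(\Delta)$ is admissible over $V$;
\item if $\rho(\Delta)$ is sub-lc, then $(X,\pi_*\Delta)$ is lc near $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Cones around $\alpha$.}
Consider rational simplicial cones $\sigma\subseteq\R_{>0}^r\cup\{0\}$ with $\alpha$ in their interior.
Each ray of $\sigma$ defines a prime divisor over $Y$.
Call $\sigma$ \emph{good} if these $r$ divisors $E$ all satisfy $A_T(E)<1$.

There are good cones in every conical neighborhood of $\alpha$.
This is clear for $r=1$.
In general, choose small vectors $x_1,\ldots,x_r$ whose images in $\R^r/\R\alpha$ span a simplex with $0$ in its interior.
By Kronecker's theorem, there are $\beta_i\in\Z^r$ and arbitrarily large $s_i$ such that $\beta_i-s_i\alpha$ is arbitrarily close to $x_i$.
The cone spanned by the $\beta_i$ has $\alpha$ in its interior, and it is good by \eqref{eq:lipschitz}.

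Choose a monomial ideal in $F_1,\ldots,F_r$ whose Newton polyhedron has a vertex with normal cone $\sigma$.
Let $Y_\sigma\to Y$ be its normalized blow-up.
The center of $v$ on $Y_\sigma$ is a toroidal stratum birational to $S$.
Let $U_\sigma$ be a small open neighborhood of its generic point.
The only $X$-exceptional divisors that can meet $U_\sigma$ are those given by the rays of $\sigma$.

Given finitely many divisors $E$ with $A_T(E)<1$, there is a klt pair $(X,\Gamma)$ with $A_{X,\Gamma}(E)<1$ for all of them.
Indeed, by \eqref{eq:onX} we may take $\Gamma=(1-\epsilon)T'$, where $T'$ is a $\Q$-divisor close to $\pi_*T$ with $0\leq T'\leq\pi_*T$.

\emph{Step 2: The model $V$.}
Fix a good cone $\sigma_1$.
Lemma~\ref{lem:completion} gives a model $W_1\to X$ containing $U_{\sigma_1}$, all of whose exceptional divisors come from rays of $\sigma_1$.
Let $V$ be the normalization of the center of $v$ on $W_1$, and let $S'$ be any resolution of $V$ dominating $S$.
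Choose $\delta$ so that $\|\Delta-T\|<\delta$ implies $A_\Delta(E)<1$ for these exceptional divisors $E$.

Now fix $\Delta$ as in the statement.
Its crepant pullback to $W_1$ is effective.
Choose a good cone $\sigma_2\subseteq\sigma_1$ so small that $\langle\beta,\nu'-\nu(D)\rangle>0$ for every nonzero $\beta\in\sigma_2$, every component $D$ of $\Delta$, and every $\nu'$ occurring in \eqref{eq:expansion} at the generic point of $S$.
After shrinking $U_{\sigma_2}$, the equation of each such $D$ is a unit times $z^{\nu(D)}$ on $U_{\sigma_2}$.
Since $\nu(\Delta)=\one$, the crepant pullback of $\Delta$ to $U_{\sigma_2}$ is the reduced toroidal boundary.
In particular, it is lc.

As $\sigma_2\subseteq\sigma_1$, we may assume that $U_{\sigma_2}$ maps to $W_1$.
Choose a klt pair $(X,\Gamma)$ as in Step 1 for the rays of both cones.
Apply Lemma~\ref{lem:completion} to the crepant pullback of $\Gamma$ to $W_1$, with $Y'$ the normalized graph of $Y_{\sigma_2}\dashrightarrow W_1$ and $U=U_{\sigma_2}$.
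We get a model $W_2\to W_1$ on which the crepant pullback of $\Delta$ is effective, and is lc at the generic point of the center of $v$.

\emph{Step 3: Adjunction.}
Let $W\to W_2$ be a dlt blow-up of this pair, and write the crepant pullback of $\Delta$ as $\Gamma_W+N$, as in (R3).
Then $v(N)=0$ and $A_{W,\Gamma_W}(v)=0$.
So the center $S_W$ of $v$ on $W$ is a stratum of $\lfloor\Gamma_W\rfloor$ that is not contained in $\Supp N$.
It is normal and dominates $V$.
Since $\C(V)\subseteq\C(S_W)\subseteq\kappa(v)=\C(V)$, the morphism $S_W\to V$ is birational.
Dlt adjunction gives
\[
 (K_W+\Gamma_W+N)|_{S_W}=K_{S_W}+\Gamma_S+N|_{S_W},\qquad\Gamma_S\geq0.
\]
The divisor $\Gamma_S+N|_{S_W}$ is computed by the Poincar\'e residue along $S_W$, which is $\Res_v$ up to a constant.
By \eqref{eq:residue}, it has the same log discrepancies as $\rho(\Delta)$.
Hence the pushforward of $\rho(\Delta)$ to $V$ is effective.
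By \eqref{eq:adjclass}, $K_{S'}+\rho(\Delta)$ is numerically trivial over $X$, and thus over $V$.
This proves (1).

Assume from now on that $\rho(\Delta)$ is sub-lc.
Every component of $N$ is a component of $\lfloor\Gamma_W\rfloor$.
If it met $S_W$, it would do so along divisors that have coefficient one in $\Gamma_S$ and positive coefficient in $N|_{S_W}$.
This is impossible, so
\begin{equation}\label{eq:disjoint}
 S_W\cap\Supp N=\varnothing.
\end{equation}

\emph{Step 4: Inversion.}
We have $K_W+\Gamma_W\sim_{\Q,X}-N$.
Fix an ample divisor $L$ on $W$ with $K_W+\Gamma_W+L$ ample, and run a $(K_W+\Gamma_W)$-minimal model program over $X$ with scaling of $L$.
By \cite{BCHM}, for every rational $t>0$ the transform of $tL-N$ is semiample over $X$ after finitely many steps.

Each step is an isomorphism near $S_W$.
Indeed, $N$ is relatively ample for the first extremal contraction, so every positive-dimensional fiber meets $\Supp N$.
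Apply (R4) to $S_W\cup\Supp N$.
By \eqref{eq:disjoint}, no such fiber meets $S_W$.
Thus \eqref{eq:disjoint} holds on the next model, and the argument repeats.

Suppose that a closed point $x\in C$ lies in the non-lc locus of $(X,\pi_*\Delta)$, which is the image of $\Supp N$.
Choose closed points $y\in S_W$ and $y'\in\Supp N$ over $x$, and divisorial valuations $w,w'$ centered at $y,y'$.
By the previous paragraph, for every rational $t>0$ there is an effective $D_t\sim_{\Q,X}tL-N$ on $W$ that does not pass through $y$.
Fix $G\geq0$ with $G\sim_{\Q,X}-L$.
Then $D_t+N+tG$ is the pullback of an effective $\Q$-Cartier divisor $Q_t$ on $X$, and
\[
 w(Q_t)=t\,w(G),\qquad w'(Q_t)\geq w'(N)>0.
\]
For small $t$, this contradicts (R5), proving (2).
\end{proof}

\subsection{Log canonical corrections and the main theorem}

\begin{theorem}\label{thm:stability}
Let $Y\to X$ be a resolution of a normal projective variety, and let $T$ be a sub-lc summable divisor on $Y$ that is admissible over $X$.
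There are $\delta>0$ and finitely many linear conditions at $T$ such that every admissible $\Q$-divisor $\Delta$ satisfying these conditions and $\|\Delta-T\|<\delta$ is sub-lc.
\end{theorem}

\begin{proof}
We use induction on $\dim X$, the case of a point being trivial.
By Lemma~\ref{lem:klt}, we may assume that $X$ is $\Q$-factorial and klt.
By Lemma~\ref{lem:locus} and \eqref{eq:continuity}, every $\Q$-divisor close enough to $T$ is sub-lc over $X\setminus Z(T)$.
The set $Z(T)$ has finitely many irreducible components.
It therefore suffices to find, for each component $C$, conditions and a bound that make $\Delta$ sub-lc over a neighborhood of $C$.

Choose $v$ with center $C$ by Lemma~\ref{lem:qm}, and take $V$ and $\rho$ from Proposition~\ref{prop:adjunction}.
The map $\rho$ is continuous and affine on summable divisors, and it preserves $\Q$-divisors.
By Lemma~\ref{lem:derivative}, the equation $\nu(\Delta)=\one$ consists of $r$ linear conditions at $T$, and $\rho(T)$ is sub-lc.
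By Lemma~\ref{lem:correction}, $T$ is a limit of admissible $\Q$-divisors $\Delta_k$ with $\nu(\Delta_k)=\one$.
Proposition~\ref{prop:adjunction}(1) then shows that $\rho(T)=\lim\rho(\Delta_k)$ is admissible over $V$.

Since $\dim V<\dim X$, the induction hypothesis gives linear conditions $\lambda_1,\ldots,\lambda_s$ at $\rho(T)$.
The functions $\lambda_i\circ\rho$ are linear conditions at $T$.
Let $\Delta$ be an admissible $\Q$-divisor which is close enough to $T$ and satisfies
\[
 \nu(\Delta)=\one,\qquad\lambda_1(\rho(\Delta))=\dots=\lambda_s(\rho(\Delta))=0.
\]
Then $\rho(\Delta)$ is admissible over $V$ and close to $\rho(T)$, so it is sub-lc.
Proposition~\ref{prop:adjunction}(2) shows that $\Delta$ is sub-lc over a neighborhood of $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:truncation}]
The divisor $T$ is admissible over $X$.
The equation $K_Y+\Delta\equiv0$ consists of finitely many linear conditions at $T$.
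Add them to the conditions of Theorem~\ref{thm:stability}, and apply Lemma~\ref{lem:correction}.
We obtain a sub-lc $\Q$-divisor $\Delta$, supported on components of $T$ and arbitrarily close to $T$, with $K_Y+\Delta\equiv0$ and $\Theta:=\pi_*\Delta\geq B$.

On the model $W$ of Lemma~\ref{lem:klt}, the divisor $\Delta$ defines an lc pair $(W,\Delta_W)$ with $K_W+\Delta_W\equiv0$.
By (R6), $K_W+\Delta_W\sim_\Q0$.
Hence $K_X+\Theta\sim_\Q0$, and $\Delta_W$ is the crepant pullback of $\Theta$.
So $(X,\Theta)$ is lc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a resolution $\pi\colon Y\to X$, and let $T_h$ be given by Proposition~\ref{prop:limit}.
By Theorem~\ref{thm:truncation}, it suffices to show that $\pi_*T_h\geq B$.
Let $\Gamma$ be the strict transform of $B$ in case (a), and its crepant pullback in case (b).
We claim that, for every prime divisor $D\subseteq X$ and every $N$,
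\begin{equation}\label{eq:monotone}
 h^N_*u=\ord_D\quad\Longrightarrow\quad A_\Gamma(u)\leq A_\Gamma(\ord_D)=1-\coeff_DB.
\end{equation}
In case (b), this follows by iterating the hypothesis.
In case (a), every $u$ with $h_*u=\ord_D$ is $e^{-1}\ord_E$ for a prime divisor $E\subseteq X$, and
\[
 eA_\Gamma(\ord_D)-A_\Gamma(\ord_E)=\coeff_ER_{h,B}\geq0.
\]
So \eqref{eq:monotone} follows by induction on $N$.

Averaging \eqref{eq:monotone} gives $(P_h^NA_\Gamma)(\ord_D)\leq1-\coeff_DB$.
By \eqref{eq:coefficient}, $\coeff_DT_h\geq\coeff_DB$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BG}]
An int-amplified endomorphism is finite, has dominant topological degree, and satisfies $R_h\geq0$.
Apply Theorem~\ref{thm:main}(a) with $B=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tower}]
Put $\Gamma_i:=(\deg p_i)^{-1}p_{i*}(B_i+R_{p_i})$.
Then $\Gamma_0=B_0$ and
\[
 K_{X_0}+\Gamma_i\sim_\Q(\deg p_i)^{-1}p_{i*}(K_{X_i}+B_i).
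\]
The difference $\Gamma_{i+1}-\Gamma_i$ is the normalized pushforward of $R_{f_i}+B_{i+1}-f_i^*B_i$, so it is effective.
By the norm and discrepancy formulas \cite[Lemma 3.2]{Yos26}, this difference is $\Q$-Cartier, and $A_{X_0,\Gamma_i}(v)$ is a weighted mean of the numbers $A_{X_i,B_i}(u)$ with $p_{i*}u=v$.
Thus $(X_0,\Gamma_i)$ is lc.

On a resolution $Y$ of $X_0$, the crepant pullbacks of the $\Gamma_i$ increase, and their classes tend to $-K_Y$.
They therefore converge to a sub-lc summable divisor, to which Theorem~\ref{thm:truncation} applies with $B=B_0$.
\end{proof}

\end{document}
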